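\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Cond}{\mathrm{Cond}}
\newcommand{\SCond}{\mathrm{SCond}}
\newcommand{\LExt}{\mathrm{LExt}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\hgt}{\mathrm{ht}}

\title{Large Subspace-Evasive Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
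\maketitle

\begin{abstract}
A set $S\subseteq\F_2^n$ is subspace evasive if each affine subspace of a given dimension contains only a few of its points. In 2004, Pudl\'ak and R\"odl raised the problem of explicitly constructing large sets that evade subspaces of dimension $n/2$. Classical sets of exponential size guarantee at most about $|S|^{1/2}$ points in such a subspace, and later work lowered the exponent by a fixed amount. We make the exponent arbitrarily small. For all constants $\eps,\delta>0$, we construct an explicit set of size $2^{\Omega(n)}$ that has at most $|S|^{\eps}$ points in every affine subspace of dimension $(1-\delta)n$. As an application, we obtain strong \emph{linear} seeded extractors with exponentially small error for which both the source and the seed may have any constant entropy rate.
\end{abstract}

\section{Introduction}

Membership in an affine subspace is one of the simplest tests that can be applied to a bit string. A sparse random subset of $\F_2^n$ has very few points in any subspace of substantial codimension. Explicit sets with this property are useful in Ramsey theory, coding theory and randomness extraction, but they have been hard to find.

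\begin{definition}[Subspace-Evasive Set]
A set $S\subseteq\F_2^n$ is $(k,T)$-subspace evasive if $|S\cap V|\leq T$ for every affine subspace $V$ of dimension at most $k$. We call $S$ \emph{explicit} if it is the image of an injective map $\F_2^v\to\F_2^n$ computable in deterministic time $\mathrm{poly}(n)$.
\end{definition}

A union bound shows that a random set of size $2^{\delta n/2}$ is $((1-\delta)n,O(n/\delta))$-subspace evasive. Work on explicit sets falls into two regimes, according to the dimension $k$.

\paragraph*{Subspaces of Small Dimension}
Guruswami \cite{Gur11} showed that sets evading low-dimensional subspaces can be used to shrink the lists of list-decodable codes. Dvir and Lovett \cite{DL12} constructed such sets over large fields, and Ben-Aroya and Shinkar \cite{BS14} treated small fields. The intersection bounds in these two papers are exponential in $k$. Brakensiek et al.\ \cite{BCC26} recently obtained near-optimal intersection bounds using subspace designs. This line of work is aimed at dimensions that are small compared with $n$.

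\paragraph*{Subspaces of Linear Dimension}
The original setting, due to Pudl\'ak and R\"odl \cite{PR04}, is $k=n/2$. They observed that if $S$ is $(n/2,T)$-subspace evasive, then the inner product matrix on $S\times S$ has no monochromatic submatrix with more than $T$ rows and more than $T$ columns. The natural measure of quality is therefore the \emph{exponent} $\log T/\log|S|$.

The columns of a BCH parity-check matrix give exponent $1/2+o(1)$, and Pudl\'ak and R\"odl gained a factor of $2^{\sqrt{\log |S|}}$ over the square-root bound. Ben-Sasson and Ron-Zewi \cite{BR15} went below exponent $1/2$ using graphs and fibers of affine extractors. They also showed that their method would reach arbitrarily small exponents given sufficiently strong affine extractors, but no such extractors are known (see \cite{DG26}). To our knowledge, it has remained open whether an explicit set of size $2^{\Omega(n)}$ can have arbitrarily small exponent. We show that it can, even against subspaces of dimension close to $n$.

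\begin{theorem}[Subspace-evasive sets over $\F_2$, see Theorem~\ref{thm:main}]
\label{thm:intro}
For all constants $\eps,\delta\in(0,1)$ there is a constant $c>0$ such that, for every sufficiently large $n$, there is an explicit $((1-\delta)n,|S|^{\eps})$-subspace-evasive set $S\subseteq\F_2^n$ with $|S|\geq 2^{cn}$.
\end{theorem}

The theorem does not match the probabilistic bound. The constant $c$ is very small and depends on $\eps$, and the intersections are polynomially small in $|S|$ rather than logarithmic. The optimal form of the Pudl\'ak--R\"odl problem remains open.

The new ingredient is an object that we call a \emph{rank correlation breaker}. It encodes several arbitrarily correlated strings so that the encoding of any high-entropy string is almost linearly independent of the encodings before it. Section~\ref{sec:overview} explains the idea.

\paragraph*{Ramsey Graphs and Extractors}
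Theorem~\ref{thm:intro} shows that the recipe of Pudl\'ak and R\"odl yields bipartite Ramsey graphs of every exponent $\eps>0$, with adjacency matrices of logarithmic rank over $\F_2$ (Corollary~\ref{cor:ramsey}). Much better Ramsey graphs are known by other methods \cite{BKSSW10,CZ19,Li23}. Logarithmic rank at every constant exponent was also achieved very recently by Li \cite{Li26}, whose paper is the closest to ours in technique. He and, independently, Doron and Goodman \cite{DG26} constructed low-error two-source extractors for every constant entropy rate.

These results do not require the encoded points to span most of the ambient space, and the extractors are not linear in either source. Subspace evasion lets us leave one of the two sources unencoded, which gives the following.

\begin{corollary}[Linear extractors with weak seeds, see Theorem~\ref{thm:lext}]
For all constants $\eps,\delta\in(0,1)$ there is an explicit $\LExt:\F_2^n\times\F_2^v\to\F_2^m$, with $v,m=\Theta(n)$, that is linear in its first argument and satisfies
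\[
(\LExt(X,Y),Y)\approx_{2^{-\Omega(n)}}(U_m,Y)
\]
for all independent $X,Y$ with $H_\infty(X)\geq\delta n$ and $H_\infty(Y)\geq\eps v$.
\end{corollary}

\paragraph*{AI Disclosure}
The proofs and the text of this paper were produced by an AI system.

\section{Notation}
Logarithms are base $2$, and $[t]=\{1,\ldots,t\}$. We write $\ip{\cdot}{\cdot}$ for the standard inner product over $\F_2$. We identify $\F_2^b$ with the field $\F_{2^b}$ through a fixed basis, and $\Tr$ is the trace to $\F_2$. A map into $\F_2^m$ has degree at most $d$ if each output bit is a polynomial of degree at most $d$ in the input bits. For $Z\subseteq(\F_2^r)^L$, we write $Z_\ell$ for the projection of $Z$ to the $\ell$-th factor, which we call the $\ell$-th \emph{row}.

Shannon entropy is denoted by $H$ and min-entropy by $H_\infty$. We write $U_m$ for a uniform $m$-bit string independent of everything else, and $\approx_\gamma$ for statistical distance at most $\gamma$.

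\section{Proof Overview}
\label{sec:overview}
It helps to state the goal in dual form. We want a map $\Enc:\F_2^v\to\F_2^n$, with $n=O(v)$, such that for every $A\subseteq\F_2^v$ of size more than $2^{\eps v}$, fewer than $\delta n$ independent linear forms are constant on $\Enc(A)$.

\subsection{A First Attempt: Odd Powers}
Consider the BCH map $y\mapsto(y,y^3,\ldots,y^{2C-1})$ on $\F_{2^v}$, for which $n=Cv$. Different sets of $C$ nonzero points have different sums, so the image of $A$ spans at least about $C\log|A|$ dimensions. For $|A|=2^{\eps v}$ this is only $\eps n$, whatever the value of $C$. This calculation gives the exponent $1/2$ mentioned above.

The same map does very well on dense sets. By the Weil bound, every nonzero linear form in its output has tiny bias. Hence only $O(v)$ independent forms can be constant on a set of size $2^{0.9v}$, and this is a small fraction of $n$ when $C$ is large.

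\subsection{Condensing to Dense Rows}
We can reduce to dense sets using a condenser with constant seed length \cite{Raz05}. It maps $y$ to $L=O(1)$ rows $z_1,\ldots,z_L\in\F_2^r$, with $r=\Omega(v)$, so that most rows range over a dense set as $y$ ranges over $A$. If we encode each row by odd powers, then each dense row spans almost all of its own coordinates. These two steps also begin Li's extractor \cite{Li26}.

The difficulty is that the rows are correlated. If they are all equal, their encodings together span only a $1/L$ fraction of the space. Li separates the rows by giving their encodings geometrically increasing lengths, and then merges the results nonlinearly. That does not suit our purpose: the longest encoding would occupy half of the coordinates, and its row could be constant on $A$. We need encodings of the \emph{same} length that cannot imitate one another.

\subsection{Separating the Rows by Degree}
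We encode row $\ell$ by a map $\Phi_\ell:\F_2^r\to\F_2^{Cr}$ of degree $\ell+1$. Hierarchies of degrees have been used before in affine extractors \cite{Bou07,Li11}, where the degree of a polynomial on a subspace can be read from its coefficients. Here the rows range over an arbitrary set $Z$, so we need a different way to tell degrees apart.

Suppose that many linear forms in $\Phi_\ell(z_\ell)$ agree on $Z$ with affine forms in the earlier encodings. Each of them then agrees on $Z$ with a polynomial of degree at most $\ell$ in the $Lr$ bits of $z$. Products of $a$ such functions therefore span a space of dimension at most
\begin{equation}
\label{eq:overview}
\left(\frac{eLr}{\ell a}\right)^{\ell a}.
\end{equation}
We will show that the products in fact span more than this. Counting the dimension of a space of products in this way is in the spirit of Shoup and Smolensky \cite{SS97} and of Raz's elusive functions \cite{Raz10}.

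\subsection{Growth of Products}
The map $\Phi_\ell$ cuts its row into $t\approx r/b$ blocks of constant length $b$, and applies $C$ odd powers of binary weight $\ell+1$ to each block. There are $\Omega(b^\ell)$ suitable exponents, so we can take $C=\Theta(b^\ell)$. Choosing $b$ separately for each $\ell$ makes $C$ the same for all rows.

After Gaussian elimination, a constant fraction of the blocks have $h=\Omega(Cb)$ forms that are independent on that block and ignore all later blocks. View $Z_\ell$ as a prefix tree with one level per block. Because $Z_\ell$ is dense, the tree branches heavily at many of these levels. At each such branching, the Weil bound supplies $h$ children that can be told apart with one factor. This yields $h^a$ linearly independent products of $a=\Omega(t)$ factors.

The lower bound is thus $\Omega(b^{\ell+1})$ per factor, while \eqref{eq:overview} is $O(b^\ell)$ per factor. For large $b$ this is a contradiction. It matters that the density required of $Z_\ell$ does not depend on $\ell$, $L$ or $b$. This lets us fix the condenser first and choose the block lengths afterwards.

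\section{Preliminaries}
\subsection{Results from Prior Work}
The main theorem uses two results from the literature. The first is the standard somewhere condenser.

\begin{theorem}[Somewhere condenser \cite{BKSSW10,Zuc07}]
\label{thm:scond}
For all constants $\eps,\beta\in(0,1)$ there is a constant $R$ such that, for all large $v$, there is a polynomial-time map $\SCond:\F_2^v\to(\F_2^w)^R$ with $w=\Omega(v)$ and the following property. If $H_\infty(Y)\geq\eps v$, then $\SCond(Y)$ is $2^{-\Omega(v)}$-close to a convex combination of distributions, each of which has a row of min-entropy at least $(1-\beta)w$.
\end{theorem}

\begin{theorem}[Weil bound, see {\cite[Theorem 5.38]{LN97}}]
\label{thm:weil}
If $P\in\F_{2^b}[u]$ has odd degree $D$, then $|\E_{u\in\F_{2^b}}(-1)^{\Tr(P(u))}|\leq(D-1)2^{-b/2}$.
\end{theorem}

We also use the usual estimate for sums of binomial coefficients.

\begin{fact}
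\label{fact:monomials}
For $1\leq D\leq M$, the functions of degree at most $D$ on $\F_2^M$ form a space of dimension $\sum_{i\leq D}\binom Mi\leq(eM/D)^D$.
\end{fact}

\subsection{Additional Lemmas}
Condensers in which most rows are good are due to Raz \cite{Raz05}. We derive the version that we need from Theorem~\ref{thm:scond}, using a merger in the style of his.

\begin{lemma}[Most rows are dense]
\label{lem:cond}
For all constants $\eps,\eta\in(0,1)$ there are constants $L$ and $\rho>0$ such that the following holds for all large $v$. There are an integer $r\in[\rho v,v]$ and polynomial-time maps $\Cond_1,\ldots,\Cond_L:\F_2^v\to\F_2^r$ such that, for every $A\subseteq\F_2^v$ with $|A|\geq2^{\eps v}$, all but at most $\eta L$ indices $\ell$ satisfy
\[
|\Cond_\ell(A)|\geq2^{(1-\eta)r}.
\]
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:scond} with $\beta=\eta^2/4$, and set $p=\lceil R/\beta\rceil$, $r=\lfloor w/p\rfloor$ and $L=p^R$. Cut the first $pr$ bits of row $i$ of $\SCond(y)$ into pieces $s_{i,1}(y),\ldots,s_{i,p}(y)\in\F_2^r$. Identify $[L]$ with $[p]^R$, and for $\sigma\in[p]^R$ define
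\[
\Cond_\sigma(y)=\sum_{i=1}^R s_{i,\sigma_i}(y).
\]

Fix $A$. We first claim that some row $i$ takes at least $2^{(1-\beta)w-1}$ values on $A$. Otherwise, consider the product of the $R$ sets of values. It contains all of $\SCond(A)$, yet has probability less than $1/2$ under any distribution with a row of min-entropy $(1-\beta)w$. This contradicts Theorem~\ref{thm:scond} for $Y$ uniform on $A$. Taking $A=\F_2^v$ in the claim also gives $(1-\beta)w\leq v+1$. Since $p\geq4$, we get $r\leq v$, and clearly $r=\Omega(v)$.

Now let $Y$ be a random variable supported on $A$ for which row $i$ is uniform over its set of values. The $p$ pieces of that row have joint entropy at least $pr-\beta w-1$. Fix $\sigma_j$ for all $j\neq i$, and let $O=(s_{j,\sigma_j}(Y))_{j\neq i}$, so that $H(O)\leq(R-1)r$. Then
\[
\sum_{\sigma_i=1}^p H(\Cond_\sigma(Y))\geq\sum_{\sigma_i=1}^p H(s_{i,\sigma_i}(Y)\mid O)\geq pr-\beta w-1-(R-1)r.
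\]
Since $w<p(r+1)$ and $R\leq\beta p$, the average over $\sigma$ of the nonnegative quantity $r-H(\Cond_\sigma(Y))$ is at most $2\beta r+2$. This is at most $\eta^2r$ for large $v$. By Markov's inequality, the quantity exceeds $\eta r$ for at most an $\eta$ fraction of the $\sigma$. Finally, $\log|\Cond_\sigma(A)|\geq H(\Cond_\sigma(Y))$.
\end{proof}

\section{Growth of Products}
\subsection{A Single Block}
We start with an odd-power encoding of prescribed degree and length.

\begin{lemma}[Block encoding]
\label{lem:block}
Let $\ell,C$ be positive integers and let $b=8\ell\lceil C^{1/\ell}\rceil$. There is a map $\psi:\F_2^b\to\F_2^{Cb}$ of degree at most $\ell+1$ such that, for every $B\subseteq\F_2^b$ with $|B|>2^{7b/8}$,
\[
\dim\{\mu\in\F_2^{Cb}:\ \ip{\mu}{\psi(\cdot)}\text{ is constant on }B\}<b/4.
\]
\end{lemma}
\begin{proof}
Let $g=\lceil C^{1/\ell}\rceil$, and consider the integers
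\[
1+\sum_{i=0}^{\ell-1}2^{ig+a_i},\qquad a_0,\ldots,a_{\ell-1}\in[g].
\]
There are $g^\ell\geq C$ of them. Each is odd, has binary weight $\ell+1$, and is less than $2^{\ell g+1}=2^{b/8+1}$. Let $E$ consist of the smallest $C$, and define
\[
\psi(u)=(u^j)_{j\in E}\in(\F_{2^b})^C.
\]
Each $u^j$ is a product of $\ell+1$ maps that are $\F_2$-linear, so $\psi$ has degree at most $\ell+1$.

For $\mu\neq0$ we can write $\ip{\mu}{\psi(u)}=\Tr(\sum_{j\in E}c_ju^j)$, where the $c_j$ are not all zero. By Theorem~\ref{thm:weil} and $b\geq8$, this function has bias at most $2^{b/8+1-b/2}\leq2^{-b/4}$.

Suppose that $W$ is a space of dimension $b/4$ such that $\ip{\mu}{\psi(\cdot)}$ takes a constant value $\kappa(\mu)$ on $B$ for every $\mu\in W$. Then $\kappa$ is linear, and
\[
\frac{|B|}{2^b}\leq\E_u\Big[2^{-b/4}\sum_{\mu\in W}(-1)^{\ip{\mu}{\psi(u)}+\kappa(\mu)}\Big]\leq2^{-b/4}+2^{-b/4}.
\]
This gives $|B|\leq2^{3b/4+1}\leq2^{7b/8}$, contrary to the hypothesis.
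\end{proof}

\subsection{Many Blocks}
To certify that many products are linearly independent, we exhibit a set of points on which they are the point indicators.

\begin{definition}[Separable Set]
Let $\mathcal F$ be a family of $\F_2$-valued functions. A set $T$ in their domain is $a$-separable by $\mathcal F$ if, for each $x\in T$, some product of $a$ members of $\mathcal F$ equals $1$ at $x$ and $0$ on $T\setminus\{x\}$. The empty product is $1$, so a single point is $0$-separable.
\end{definition}

\begin{theorem}
\label{thm:growth}
Let $\psi:\F_2^b\to\F_2^{Cb}$ be as in Lemma~\ref{lem:block}, and let $\alpha\in(0,1)$ satisfy $\alpha C\geq2$ and $b\geq128/\alpha$. Suppose that
\begin{enumerate}
\item $U\subseteq(\F_2^b)^t$ has size at least $2^{(1-\alpha/128)bt}$, and
\item $\Lambda\subseteq(\F_2^{Cb})^t$ is a subspace of dimension at least $\alpha Cbt/2$.
\end{enumerate}
Let $h=\lceil\alpha Cb/8\rceil$, and let $\mathcal F$ consist of the functions
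\[
x\mapsto\kappa+\sum_{j=1}^t\ip{\lambda_j}{\psi(x_j)},\qquad\lambda\in\Lambda,\ \kappa\in\F_2.
\]
Then, for some integer $a\geq\alpha t/8$, the set $U$ has a subset of size $h^a$ that is $a$-separable by $\mathcal F$.
\end{theorem}
\begin{proof}
We put $\Lambda$ in triangular form, assign a height to each node of the prefix tree of $U$, and bound the number of leaves in terms of the height of the root. The last step resembles the Sauer--Shelah lemma for Littlestone dimension \cite{BPS09}.

\paragraph*{Triangular form}
For $j\in[t]$, let
\[
\Lambda_j=\{\lambda_j:\ \lambda\in\Lambda,\ \lambda_{j+1}=\cdots=\lambda_t=0\}\subseteq\F_2^{Cb}.
\]
Then $\sum_j\dim\Lambda_j=\dim\Lambda$. Let $J=\{j:\dim\Lambda_j\geq\alpha Cb/4\}$. We have $\alpha Cbt/2\leq|J|Cb+\alpha Cbt/4$, and so $|J|\geq\alpha t/4$.

\paragraph*{Heights}
A \emph{node} is a prefix $u=(x_1,\ldots,x_j)$ of an element of $U$, where $0\leq j\leq t$. Its children are the nodes that extend it by one block. Let $\hgt(u)$ be the largest integer $a\geq0$ for which some $h^a$ elements of $U$ extending $u$ form a set that is $a$-separable by $\mathcal F$. This is well defined, because $a=0$ always qualifies and $h\geq2$. The height of a child is at most the height of its parent.

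\begin{claim}
\label{claim:children}
If $j\in J$ and $u$ is a node of length $j-1$, then at most $2^{7b/8}$ children of $u$ have the same height as $u$.
\end{claim}
\begin{proof}
Let $a=\hgt(u)$, and let $B$ be the set of $s\in\F_2^b$ for which $(u,s)$ is a node of height $a$. For $s\in B$, choose an $a$-separable set $T_s\subseteq U$ of $h^a$ extensions of $(u,s)$. Suppose that $|B|>2^{7b/8}$.

By Lemma~\ref{lem:block}, the functions $\ip{\mu}{\psi(\cdot)}$ with $\mu\in\Lambda_j$, restricted to $B$, form a space of dimension at least $\alpha Cb/4-b/4\geq\alpha Cb/8$. The dimension is an integer, so it is at least $h$. Hence there are $s_1,\ldots,s_h\in B$ and $\mu_1,\ldots,\mu_h\in\Lambda_j$ such that $\ip{\mu_i}{\psi(s_k)}=1$ exactly when $i=k$.

Extend $\mu_i$ to a vector of $\Lambda$ that vanishes after block $j$. On the extensions of $u$, the first $j-1$ blocks contribute a constant to the corresponding function, and we can cancel it by choosing $\kappa$. This gives $f_i\in\mathcal F$ that equals $1$ on $T_{s_i}$ and $0$ on $T_{s_k}$ for every $k\neq i$.

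For $x\in T_{s_i}$, multiply the product that isolates $x$ within $T_{s_i}$ by $f_i$. The result isolates $x$ within $T_{s_1}\cup\cdots\cup T_{s_h}$. This union is therefore an $(a+1)$-separable set of $h^{a+1}$ extensions of $u$, contradicting $\hgt(u)=a$.
\end{proof}

\paragraph*{Counting leaves}
Let $a$ be the height of the root. For $x\in U$, let $I(x)$ be the set of $j\in J$ at which the height drops strictly from $(x_1,\ldots,x_{j-1})$ to $(x_1,\ldots,x_j)$. Heights are nonnegative and never increase along a path, so $|I(x)|\leq a$.

Fix $I\subseteq J$ with $|I|\leq a$, and choose an $x$ with $I(x)=I$ one block at a time. By Claim~\ref{claim:children}, there are at most $2^{7b/8}$ choices at each $j\in J\setminus I$. There are at most $2^b$ choices at every other $j$. Summing over the at most $2^t$ sets $I$ gives
\[
2^{(1-\alpha/128)bt}\leq|U|\leq2^t\cdot2^{bt-(b/8)(|J|-a)}.
\]
Hence $a\geq|J|-\alpha t/16-8t/b\geq\alpha t/8$. The definition of the height of the root now provides the required set.
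\end{proof}

\section{Rank Correlation Breaking}
A correlation breaker \cite{Coh16} makes the output of a good row statistically independent of the outputs of other rows. We need an analogue for linear independence, in which the total output is much longer than the available entropy.

\begin{definition}[Rank Correlation Breaker]
\label{def:rcb}
Maps $\Phi_1,\ldots,\Phi_L:\F_2^r\to\F_2^M$ form an $(\eta,\alpha)$-rank correlation breaker if the following holds for every $Z\subseteq(\F_2^r)^L$ and every $\ell$ with $|Z_\ell|\geq2^{(1-\eta)r}$. Let $D_\ell(Z)$ be the space of all $\lambda_\ell\in\F_2^M$ for which there exist $\lambda_1,\ldots,\lambda_{\ell-1}\in\F_2^M$ making
\[
z\mapsto\sum_{i=1}^{\ell}\ip{\lambda_i}{\Phi_i(z_i)}
\]
constant on $Z$. Then $\dim D_\ell(Z)\leq\alpha M$.
\end{definition}

\begin{algorithm}[ht]
\caption{Row Encoding ($\Phi_\ell$)}
\label{alg:row}
\begin{algorithmic}
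\STATE \textbf{Input:} a row $z\in\F_2^r$.
\STATE \textbf{Output:} a string in $\F_2^{Cr}$.
\STATE \textbf{Sub-Routines and Parameters:} $b=8\ell\lceil C^{1/\ell}\rceil$, $t=\lfloor r/b\rfloor$, and the map $\psi$ from Lemma~\ref{lem:block} for $\ell$ and $C$.
\STATE 1. Cut the first $bt$ bits of $z$ into blocks $x_1,\ldots,x_t\in\F_2^b$.
\STATE 2. Output $(\psi(x_1),\ldots,\psi(x_t))$, padded with zeros to length $Cr$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:rcb}
Fix $\alpha\in(0,1)$ and positive integers $L$ and $C$ with
\[
C\geq C_0:=\big\lceil(1000L^2/\alpha^2)^{L^2}\big\rceil.
\]
For all sufficiently large $r$, the maps $\Phi_1,\ldots,\Phi_L$ of Algorithm~\ref{alg:row} form an $(\alpha/256,\alpha)$-rank correlation breaker.
\end{theorem}
\begin{proof}
Let $\eta=\alpha/256$. Suppose that $|Z_\ell|\geq2^{(1-\eta)r}$ and $\dim D_\ell(Z)>\alpha Cr$. Let $b,t,\psi$ be the parameters of row $\ell$. The bound on $C$ gives $\alpha C\geq2$ and $b\geq8C^{1/L}\geq128/\alpha$. We take $r\geq2b/\alpha$, so in particular $bt\leq r\leq2bt$.

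\paragraph*{Many independent products}
Let $U$ be the projection of $Z_\ell$ to its first $bt$ bits. Then
\[
|U|\geq2^{bt-\eta r}\geq2^{(1-\alpha/128)bt}.
\]
Let $\Lambda$ be obtained from $D_\ell(Z)$ by deleting the padding coordinates. There are fewer than $Cb$ of these, so
\[
\dim\Lambda\geq\alpha Cr-Cb\geq\alpha Cbt/2.
\]
Theorem~\ref{thm:growth} gives an integer $a\geq\alpha t/8\geq\alpha r/(16b)$ and a set $T\subseteq U$ of size $h^a$ that is $a$-separable by the associated family $\mathcal F$. Here $h\geq\alpha Cb/8\geq2$. Since $h^a\leq2^r$, we also have $1\leq a\leq r$.

\paragraph*{Few polynomials of low degree}
View each $f\in\mathcal F$ as a function of $z\in(\F_2^r)^L$ through the first $bt$ bits of $z_\ell$. By the definition of $D_\ell(Z)$, the function $f$ agrees on $Z$ with an affine form in $\Phi_1(z_1),\ldots,\Phi_{\ell-1}(z_{\ell-1})$. The map $\Phi_i$ has degree at most $i+1$. Hence $f$ agrees on $Z$ with a polynomial of degree at most $\ell$ in the $Lr$ bits of $z$.

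For each $x\in T$, choose one point of $Z$ whose $\ell$-th row begins with $x$. On these $h^a$ points, every point indicator is a product of $a$ members of $\mathcal F$, and is therefore the restriction of a polynomial of degree at most $\ell a$. The indicators are linearly independent, so Fact~\ref{fact:monomials} gives
\[
h^a\leq\left(\frac{eLr}{\ell a}\right)^{\ell a}\leq\left(\frac{44Lb}{\alpha}\right)^{\ell a}.
\]

\paragraph*{Comparing the bounds}
Take $a$-th roots, and use $h\geq\alpha Cb/8$ and $b\leq16LC^{1/\ell}$. We obtain
\[
C\leq\frac8\alpha\left(\frac{44L}{\alpha}\right)^{\ell}b^{\ell-1}\leq\left(\frac{704L^2}{\alpha^2}\right)^{\ell}C^{1-1/\ell}.
\]
Thus $C\leq(704L^2/\alpha^2)^{\ell^2}<C_0$, a contradiction.
\end{proof}

\section{Subspace-Evasive Sets}
The final encoding condenses its input and applies the rank correlation breaker to the rows. It also includes a copy of the input, which makes it injective.

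\begin{algorithm}[ht]
\caption{Subspace-Evasive Encoding ($\Enc$)}
\label{alg:enc}
\begin{algorithmic}
\STATE \textbf{Input:} $y\in\F_2^v$.
\STATE \textbf{Output:} a string in $\F_2^n$.
\STATE \textbf{Sub-Routines and Parameters:}
\STATE Let $\alpha=\delta/4$ and $\eta=\alpha/256$.
\STATE Let $L,\rho$ be given by Lemma~\ref{lem:cond} for $\eps,\eta$, and $C_0$ by Theorem~\ref{thm:rcb} for $\alpha,L$.
\STATE Let $v=\lfloor\delta n/(8LC_0)\rfloor$, and let $\Cond_\ell:\F_2^v\to\F_2^r$ be the maps of Lemma~\ref{lem:cond}.
\STATE Let $C=\lfloor(n-v)/(Lr)\rfloor$, and let $\Phi_\ell:\F_2^r\to\F_2^{Cr}$ be the maps of Algorithm~\ref{alg:row}.
\STATE 1. Compute $z_\ell=\Cond_\ell(y)$ for each $\ell\in[L]$.
\STATE 2. Output $(\Phi_1(z_1),\ldots,\Phi_L(z_L),y)$, padded with zeros to length $n$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:main}
Fix $\eps,\delta\in(0,1)$. For all sufficiently large $n$, the map $\Enc:\F_2^v\to\F_2^n$ of Algorithm~\ref{alg:enc} is injective and computable in time $\mathrm{poly}(n)$, and $v=\Omega(n)$. Every affine subspace of dimension at most $(1-\delta)n$ contains at most $2^{\eps v}$ points of its image.
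\end{theorem}
\begin{proof}
We first check the parameters. Since $r\leq v\leq n/(8LC_0)$, we have $C\geq C_0$. Since $r\geq\rho v=\Omega(n)$, we have $C=O(1)$. So $C$ takes only finitely many values as $n$ varies, and Theorem~\ref{thm:rcb} applies for all large $n$. The blocks have constant length, so $\Enc$ runs in polynomial time. The number of output coordinates outside the $L$ row encodings is
\begin{equation}
\label{eq:extra}
n-LCr\leq v+Lr\leq2Lv\leq\delta n/4.
\end{equation}

Now let $A\subseteq\F_2^v$ have size at least $2^{\eps v}$. Let $\Gamma$ be the space of $\lambda\in\F_2^n$ for which $\ip{\lambda}{\Enc(\cdot)}$ is constant on $A$. It suffices to prove that $\dim\Gamma<\delta n$, because then $\Enc(A)$ lies in no affine subspace of dimension at most $(1-\delta)n$.

Put $Z=\{(\Cond_1(y),\ldots,\Cond_L(y)):y\in A\}$. For $0\leq\ell\leq L$, let $\Gamma_\ell$ be the subspace of $\Gamma$ supported on the first $\ell$ row encodings. Then $\Gamma_0=\{0\}$, and $\dim\Gamma\leq\dim\Gamma_L+\delta n/4$ by \eqref{eq:extra}. Projection to the $\ell$-th row encoding maps $\Gamma_\ell$ into $D_\ell(Z)$ with kernel $\Gamma_{\ell-1}$. Hence
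\[
\dim\Gamma_L\leq\sum_{\ell=1}^L\dim D_\ell(Z).
\]

By Lemma~\ref{lem:cond}, all but at most $\eta L$ rows satisfy $|Z_\ell|\geq2^{(1-\eta)r}$. Each of these contributes at most $\alpha Cr$ to the sum, by Theorem~\ref{thm:rcb}. Each remaining row contributes at most $Cr$. Therefore
\[
\dim\Gamma\leq(\alpha+\eta)LCr+\delta n/4\leq\left(\frac14+\frac1{1024}+\frac14\right)\delta n<\delta n.\qedhere
\]
\end{proof}

\section{Applications}
We first record the consequence that motivated Pudl\'ak and R\"odl, together with their argument.

\begin{corollary}[Inner product Ramsey graphs]
\label{cor:ramsey}
Let $S$ be the image of $\Enc$ for $\delta=1/2$, so that $n=O(\log|S|)$. If $A,B\subseteq S$ both have size more than $|S|^\eps$, then the inner product is not constant on $A\times B$.
\end{corollary}
\begin{proof}
If it is constant, then $\ip{a+a'}{b+b'}=0$ for all $a,a'\in A$ and $b,b'\in B$. The affine hulls of $A$ and $B$ then have dimensions summing to at most $n$. One of them has dimension at most $n/2$, contradicting Theorem~\ref{thm:main}.
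\end{proof}

To obtain extractors we follow the approximate duality method of Ben-Sasson and Ron-Zewi \cite{BR15}. They derived a qualitative form of the next theorem from the polynomial Freiman--Ruzsa conjecture, which has since been proved \cite{GGMT25}. We quote the quantitative form due to Doron and Goodman.

\begin{theorem}[Approximate duality {\cite[Theorem 1.3]{DG26}}]
\label{thm:ad}
There is an absolute constant $K\geq1$ such that the following holds. Suppose that $A,B\subseteq\F_2^n$ satisfy $|\E_{a\in A,b\in B}(-1)^{\ip ab}|\geq2^{-\zeta n}$. Then the inner product is constant on $A'\times B'$ for some $A'\subseteq A$ and $B'\subseteq B$, each of relative size at least $2^{-K\zeta^{1/(K+1)}n}$.
\end{theorem}

\begin{theorem}[Linear extractors with weak seeds]
\label{thm:lext}
Fix $\eps,\delta\in(0,1)$. For all sufficiently large $n$ there is a polynomial-time map $\LExt:\F_2^n\times\F_2^v\to\F_2^m$, with $v,m=\Theta(n)$, such that
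\begin{enumerate}
\item $\LExt(\cdot,y)$ is linear for every $y$, and
\item $(\LExt(X,Y),Y)\approx_{2^{-\Omega(n)}}(U_m,Y)$ whenever $X,Y$ are independent, $H_\infty(X)\geq\delta n$ and $H_\infty(Y)\geq\eps v$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\Enc:\F_2^v\to\F_2^n$ from Theorem~\ref{thm:main} with parameters $\eps/4$ and $\delta/2$, and let $c>0$ be a constant with $v\geq cn$. Put $\theta=\min(\delta/4,\eps c/4)$, and choose a constant $\zeta\in(0,\theta]$ with $K\zeta^{1/(K+1)}\leq\theta$. Let $m=\lfloor\zeta n\rfloor$. Construct the field $\F_{2^n}$ in polynomial time \cite{Sho90}, fix $\F_2$-linearly independent elements $\gamma_1,\ldots,\gamma_m$, and define
\[
\LExt(x,y)=\big(\ip{\gamma_ix}{\Enc(y)}\big)_{i\in[m]}.
\]
This is linear in $x$. Each nonzero parity of the output has the form $\ip{\gamma x}{\Enc(y)}$ with $\gamma\neq0$.

By convexity, we may assume that $X$ is uniform on a set $A$ of size $2^{\lfloor\delta n\rfloor}$. For $\gamma\neq0$ and $\sigma\in\{\pm1\}$, let
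\[
B_{\gamma,\sigma}=\Big\{y:\ \sigma\cdot\E_{x\in A}(-1)^{\ip{\gamma x}{\Enc(y)}}\geq2^{-\zeta n}\Big\}.
\]
We claim that $|B_{\gamma,\sigma}|\leq2^{\eps v/2}$. If not, apply Theorem~\ref{thm:ad} to $\gamma A$ and $\Enc(B_{\gamma,\sigma})$. It gives a set $A'$ of size at least $2^{\delta n/2}$ and a set $B'\subseteq\Enc(\F_2^v)$ of size more than $2^{\eps v/2-\theta n}\geq2^{\eps v/4}$, with constant inner product between them. Then $B'$ lies in an affine subspace of codimension at least $\log|A'|\geq\delta n/2$. This contradicts Theorem~\ref{thm:main}.

Call $y$ \emph{bad} if it belongs to $B_{\gamma,\sigma}$ for some nonzero $\gamma$ in the span of $\gamma_1,\ldots,\gamma_m$ and some $\sigma$. Since $m\leq\eps v/4$, the probability that $Y$ is bad is at most $2^{m+1+\eps v/2-\eps v}\leq2^{1-\eps v/4}$. If $y$ is not bad, every nonzero parity of $\LExt(X,y)$ has bias below $2^{-\zeta n}$. By Parseval's identity and Cauchy--Schwarz, $\LExt(X,y)$ is then within distance $2^{m/2-\zeta n}\leq2^{-\zeta n/2}$ of uniform. Averaging over $Y$ completes the proof.
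\end{proof}

\section{Open Directions}
The main remaining problem is to approach the probabilistic bound. As Brakensiek et al.\ \cite{BCC26} point out, a near-optimal set would give bipartite Ramsey graphs with monochromatic bicliques of only logarithmic size.

A first step would be a set of size $2^{cn}$, for one fixed $c>0$, with $2^{o(n)}$ points in every subspace of dimension $n/2$. Our method does not give this. A smaller $\eps$ requires more condenser rows, and more rows require higher degrees and longer encodings.

A second step would be to reach size $2^{(\delta-\eps)n}$ with intersections of size $2^{\eps n}$, for subspaces of dimension $(1-\delta)n$. Each linear equation would then have to remove almost a full bit of entropy. Our growth argument uses many equations per block to remove the entropy of that block, so a different idea seems necessary.

\end{document}
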